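\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{teor}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Quantum renormalization in the thermodynamic limit]{Quantum renormalization in the thermodynamic limit and many-body localization in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the KAM renormalization problem for quantum lattice systems in the thermodynamic limit. The unperturbed Hamiltonian is a sum of commuting local operators on $\Z^d$ with nonresonant frequencies, which may be bounded. For every small short-range perturbation we construct a short-range integrable counterterm and a quasi-local unitary that conjugates the renormalized system to the unperturbed one. The quantum Lindstedt series converge in a disc independent of the volume. This gives fully many-body localized Hamiltonians in every dimension whose off-diagonal part is prescribed arbitrarily, and it determines all thermodynamic limits of their eigenstates.
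\end{abstract}

\maketitle

\section{Introduction and main results}

This paper treats the \textit{renormalization problem} for quantum systems with arbitrarily many degrees of freedom. The classical problem was raised by Gallavotti \cite{Ga}, by analogy with Wick ordering, and studied in \cite{El89,GM}. One perturbs a linear Hamiltonian $\omega\cdot\xi$ and asks for a function of the actions whose subtraction restores the original dynamics up to conjugacy. In the quantum problem one is given $L=\sum_x\omega_xN_x$, where the $N_x$ commute, and a perturbation $V$. One looks for a \textit{counterterm} $R$ commuting with every $N_x$ and for a unitary $U$ such that
\begin{equation}\label{e:problem}
U^*(L+tV-R)\,U=L .
\end{equation}
The formal solution in powers of $t$ is the quantum Lindstedt series.

Arnaiz \cite{Ar20} solved \eqref{e:problem} for the Diophantine transport operator on a torus and perturbations of size $O(\hbar)$. His paper \cite{Ar23}, which is our starting point, uses Eliasson's trees to study the dependence of the series on $\hbar$ and the semiclassical measures of the renormalized operator. Convergent quantum normal forms also appear in \cite{GP}. For one particle on a lattice, \eqref{e:problem} is the inverse spectral problem solved by Craig \cite{Cr} and P\"oschel \cite{Po}. In these works the number of degrees of freedom is fixed. Infinite-dimensional classical results such as \cite{FSW,CGP} require the amplitudes or the interaction to decay at infinity.

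Our aim is to solve \eqref{e:problem} for an \textit{extensive} perturbation, which has the same strength at every site of $\Z^d$. The usual small divisor theory then fails for every bounded sequence $\omega$. Indeed, if $|\omega_x|\le1$, the pigeonhole principle gives on any $n$ sites a nonzero vector $\nu$ with entries $0,\pm1$ such that
\begin{equation}\label{e:pigeon}
|\omega\cdot\nu|\le \frac{n}{2^n-1}.
\end{equation}
Exponentially small divisors thus occur at every scale, and no condition of Bryuno type can hold.

The question is tied to \textit{many-body localization}. A Hamiltonian is called fully localized if it is diagonalized by a unitary that preserves locality uniformly in the volume; see \cite{Hu}. For random spin chains, Imbrie \cite{Im} gave a KAM construction under an assumption on level spacings. It was amended and formally verified in \cite{B}, which also treats chains with very weak links unconditionally. De Roeck, Giacomin, Huveneers and Pro\'sniak \cite{DGHP} proved localization of chains without resonances. These results are one-dimensional. For $d\ge2$, physical arguments predict that localization fails for independent disorder \cite{CPLS,DH}. We know of no earlier theorem in $d\ge2$ that diagonalizes a general extensive interaction at all energies, with or without a counterterm.

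\subsection{Main results.}

Attach a Hilbert space $\mathcal H_x$ to each $x\in\Z^d$, and use the $\ell^1$ distance on $\Z^d$. For finite $X$, let $\B_X$ be the algebra of bounded operators on $\bigotimes_{x\in X}\mathcal H_x$, with the usual inclusions. Let $(N_x)_{x\in\Z^d}$ be commuting self-adjoint operators with spectrum in $\Z$, such that $N_x$ acts on the sites within a fixed distance $r$ of $x$. For $\omega\in\R^{\Z^d}$ and finite $\Lambda$ we set
$$
L_{\omega,\Lambda}=\sum_{x\in\Lambda}\omega_xN_x .
$$
An operator $O$ has \textit{momentum} $\nu$ if $e^{i\theta N_x}Oe^{-i\theta N_x}=e^{i\theta\nu_x}O$ for all $x\in\Z^d$ and $\theta\in\R$.

A \textit{mode} is a pair $\alpha=(S,\nu)$, where $S\subset\Z^d$ is finite, nonempty and connected, and $\nu$ is an integer vector supported in $S$. Its size is $|\alpha|=|S|+\sum_x|\nu_x|$. An \textit{interaction} is a family $V=(V_\alpha)$ such that $V_{S,\nu}\in\B_S$ has momentum $\nu$. We write
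$$
\|V\|_s=\sup_\alpha e^{s|\alpha|}\|V_\alpha\|,\qquad V_\Lambda=\sum_{S\subset\Lambda}\sum_\nu V_{S,\nu}.
$$
The interaction is \textit{real} if $V_{S,-\nu}=V_{S,\nu}^*$, and \textit{integrable} if $V_{S,\nu}=0$ for $\nu\ne0$. The basic example is that of \textit{free spins}, where $\mathcal H_x=\mathbb C^2$ and $N_x=(1+\sigma^z_x)/2$. Integrable interactions are then classical, that is, functions of the $\sigma_x^z$.

Our arithmetic condition bears on products of divisors. A \textit{word} is a sequence $\x=((x_1,m_1),\dots,(x_p,m_p))$ of letters in $\Z^d\times\Z$. Its \textit{length} is
$$
\ell(\x)=\sum_{i=1}^p\log_2(2+|m_i|)+\sum_{i=2}^p\log_2(1+|x_i-x_{i-1}|)\ \ge p .
$$
An interval $I\subset\{1,\dots,p\}$ has momentum $\nu(I)=\sum_{i\in I}m_i\delta_{x_i}$. A family of intervals is \textit{nested} if any two of them are disjoint or comparable by inclusion.

\begin{definition}
Let $\tau\ge1$. We say that $\omega$ is $\tau$-nonresonant if
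\begin{equation}\label{e:NR}
\prod_{i=1}^q|\omega\cdot\nu(I_i)|\ge e^{-\tau\ell(\x)}
\end{equation}
for every word $\x$ and every nested family $I_1,\dots,I_q$ with linearly independent momenta.
\end{definition}

\begin{teor}\label{t:main}
There is $s_0=s_0(d,\tau)$ with the following property. Let $\omega$ be $\tau$-nonresonant, let $s\ge0$, and let $V$ be a real interaction with $\|V\|_{s+s_0}\le1$. Then there exist an integrable interaction $R(t)$ and, for every finite $\Lambda$, an invertible operator $U_\Lambda(t)\in\B_\Lambda$ with $U_\Lambda(0)=\operatorname{Id}$. Both are given by power series that converge for $|t|\le1$, and they satisfy:
\begin{enumerate}
\item[(i)] $\|R(t)\|_s\le|t|$, and
$$
U_\Lambda(t)^{-1}\big(L_{\omega,\Lambda}+tV_\Lambda-R(t)_\Lambda\big)U_\Lambda(t)=L_{\omega,\Lambda}.
$$
\item[(ii)] If $X\subset\Lambda$ and $O\in\B_X$, then $U_\Lambda^{\mp1}OU_\Lambda^{\pm1}=O+\sum_{X\subset Y\subset\Lambda}O^\pm_Y$. Here $O_Y^\pm\in\B_Y$ is independent of $\Lambda$, it vanishes unless every connected component of $Y$ meets $X$, and
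$$
\sum_Ye^{s|Y\setminus X|}\|O_Y^\pm\|\le\big(e^{|t||X|}-1\big)\|O\|.
$$
\item[(iii)] For real $t$, the interaction $R(t)$ is real and $U_\Lambda(t)$ is unitary.
\end{enumerate}
\end{teor}

In spite of \eqref{e:pigeon}, the hypothesis on $\omega$ can be met near any given sequence.

\begin{teor}\label{t:freq}
There is $\tau=\tau(d)$ such that, for every $h\in\R^{\Z^d}$, some $\tau$-nonresonant $\omega$ satisfies $\sup_x|\omega_x-h_x|\le1/2$. The $\tau$-nonresonant elements of $[1,2]^{\Z^d}$ carry a translation invariant ergodic probability measure.
\end{teor}

We next describe the renormalized Hamiltonian $H_\Lambda=L_{\omega,\Lambda}+tV_\Lambda-R(t)_\Lambda$. Part (ii) below plays the role of the description of semiclassical measures in \cite{Ar20,Ar23}, with $\Lambda\uparrow\Z^d$ in place of $\hbar\to0$.

\begin{teor}\label{t:loc}
Under the hypotheses of Theorem \ref{t:main}, let $t\in[-1,1]$.
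\begin{enumerate}
\item[(i)] For $X,X'\subset\Lambda$, $O\in\B_X$ and $O'\in\B_{X'}$,
$$
\sup_{T\in\R}\big\|[e^{iTH_\Lambda}Oe^{-iTH_\Lambda},O']\big\|\le2e^{|t|(|X|+|X'|)}e^{-s(\dist(X,X')-2r)}\|O\|\|O'\|.
$$
\item[(ii)] For free spins, $H_\Lambda$ has simple spectrum, and $\Phi_t(O)=\lim_\Lambda U_\Lambda^*OU_\Lambda$ defines an automorphism of the quasi-local algebra. The weak-$\star$ limits of eigenstates of $H_\Lambda$ as $\Lambda\uparrow\Z^d$ are exactly the states $\varphi_\eta\circ\Phi_t$, where $\eta\in\{0,1\}^{\Z^d}$ and $\varphi_\eta$ is the product state with $N_x=\eta_x$.
\end{enumerate}
\end{teor}

Localized Hamiltonians are easily produced by conjugating $L$ with a chosen quasi-local unitary. The point of Theorem \ref{t:main} is that $V$ is prescribed. In particular, every short-range spin Hamiltonian can be localized by a classical interaction of comparable strength.

\begin{corol}\label{c:any}
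Consider free spins, and take $\tau$ as in Theorem \ref{t:freq}. Let $h\in\R^{\Z^d}$ be arbitrary, and let $V$ be real with $0<\|V\|_{s+s_0}<\infty$. There is a real classical interaction $D$, with $\|D\|_s\le2e^s\|V\|_{s+s_0}$, such that each $L_{h,\Lambda}+V_\Lambda+D_\Lambda$ is conjugate to a free spin Hamiltonian by a unitary satisfying Theorem \ref{t:main}(ii) with $t=1$.
\end{corol}

\begin{remark}
Suppose the $N_x$ are uniformly bounded. Expanding in momenta shows that a bounded perturbation of finite range has $\|V\|_s<\infty$ for all $s$, so Theorem \ref{t:main} applies to its small multiples. For example, place spins on $2\Z^d$ and take $\mathcal H_x=\mathbb C$ elsewhere. Let $N_x=\sigma^z_x$ at a spin, $N_x=\sigma^z_y\sigma^z_{y'}$ at the midpoint of two neighbouring spins $y,y'$, and $N_x=0$ otherwise. Our construction commutes with translations. Theorem \ref{t:freq} therefore gives, in every dimension, a stationary random Ising model with bounded, exponentially decaying couplings that is fully localized in a given small uniform transverse field. Other commuting Hamiltonians, such as the toric code, are covered in the same way.
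\end{remark}

\begin{remark}
For $\mathcal H_x=L^2(\mathbb T)$ and $N_x=-i\partial_{q_x}$, the operator $\hbar L_{\omega,\Lambda}$ is the transport operator of \cite{Ar20,Ar23} on $\mathbb T^\Lambda$. Consider a real symbol $v=\sum v_{S,\nu}(\xi_S)e^{i\nu\cdot q}$ with $\sup|v_\alpha|\le e^{-s_0|\alpha|}$. The Weyl quantization of each summand is a weighted shift of norm at most $\sup|v_\alpha|$. Hence $\hbar L_{\omega,\Lambda}+t\operatorname{Op}_\hbar(v)$ is renormalizable for $|t|\le\hbar$, whatever the dimension of the torus. We make no claim for $|t|\gg\hbar$.
\end{remark}

\begin{remark}
The counterterm depends on $\omega$, $V$ and $t$, and in general it has infinite range. Also, \eqref{e:NR} excludes rare resonant regions, so it fails almost surely for independent identically distributed frequencies on all of $\Z^d$. We do not assert localization without a counterterm, and our results do not conflict with \cite{CPLS,DH}.
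\end{remark}

\section{The Lindstedt series}\label{s:series}

In Sections \ref{s:series} and \ref{s:convergence}, $\omega$ and $V$ are as in Theorem \ref{t:main}, and $C$ denotes constants that depend only on $d$ and $\tau$.

We build the series by a Newton iteration. A correction to the counterterm is made in the original variables, so it is conjugated by all the previous transformations. A direct estimate of this conjugation would lose a fixed part of the decay rate at each step. To avoid this, we also expand the map that transports counterterms, and we remove its connected parts of momentum zero as the iteration proceeds.

\subsection{Terms and polymers}

For each \textit{level} $l\ge0$ we define a set $\mathcal T_l$ of \textit{terms} and a set $\mathcal P_l$ of \textit{polymers}. Both kinds of objects are called \textit{diagrams}. A diagram $g$ has a connected support $S(g)$, a momentum $\nu(g)$ supported in $S(g)$, and a size $n(g)$. We say that two diagrams, or a diagram and a set, \textit{meet} if their supports intersect.

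A term $g$ has a value $W_g\in\B_{S(g)}$ of momentum $\nu(g)$. The value $w_\gamma$ of a polymer $\gamma$ is a map on local operators. It is a linear combination of nonempty products $\ad B_1\cdots\ad B_m$, where $\ad B=[B,\cdot\,]$ and the $B_i\in\B_{S(\gamma)}$ have momenta with sum $\nu(\gamma)$. Thus the values of polymers that do not meet commute, and
\begin{equation}\label{e:kill}
w_\gamma\B_X\subset\B_{X\cup S(\gamma)},\qquad w_\gamma\B_X=0\quad\text{if }X\cap S(\gamma)=\emptyset .
\end{equation}

At level $0$ there are no polymers, and the terms are the modes, with $W_\alpha=V_\alpha$ and $n(\alpha)=|\alpha|$. Every later diagram is created from a finite family of diagrams of the preceding level, its \textit{children}. Its support is the union of their supports. Its momentum and size are the sums of theirs, counted with multiplicity. The level at which a diagram is created is part of its data.

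A finite multiset of diagrams is \textit{connected} if the graph joining the members that meet is connected. The letter $\Gamma$ always denotes a finite set of polymers with pairwise disjoint supports, and $w_\Gamma=\prod_{\gamma\in\Gamma}w_\gamma$. There is no cancellation among the momenta of the members of $\Gamma$.

Given maps $f_a$ and a multiset $\mathbf a$ of cardinality $|\mathbf a|=m$, put
$$
E_{\mathbf a}[f]=\frac1{m!}\sum f_{a_m}\cdots f_{a_1},
$$
where the sum is over the distinct orderings of $\mathbf a$. Then
\begin{equation}\label{e:E}
\exp\sum_af_a=\sum_{\mathbf a}E_{\mathbf a}[f],\qquad \|E_{\mathbf a}[f]\|\le\prod_{a\in\mathbf a}\|f_a\|.
\end{equation}
If $\mathbf a$ and $\mathbf a'$ have no common member and the maps of $\mathbf a$ commute with those of $\mathbf a'$, then $E_{\mathbf a+\mathbf a'}=E_{\mathbf a}E_{\mathbf a'}$.

\subsection{The iteration}

Let $u_j=(3/2)^j$. Step $j\ge0$ consists of three moves. In each move, the diagrams that are not explicitly removed are kept with their values.

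\medskip
\noindent\textbf{(a) From level $3j$ to level $3j+1$.} Remove the terms of momentum zero. For each such term $g$, and each nonempty $\Gamma$ all of whose members meet $g$, create the term $(g,\Gamma)$ with value $-w_\Gamma W_g$.

\medskip
\noindent\textbf{(b) From level $3j+1$ to level $3j+2$.} A term $a\in\mathcal T_{3j+1}$ is a \textit{generator} of step $j$ if $|\omega\cdot\nu(a)|\ge e^{-u_j}$. In that case we put
$$
A_a=\frac{W_a}{\omega\cdot\nu(a)} .
$$
The other terms of nonzero momentum in $\mathcal T_{3j+1}$ are called \textit{resonant} at step $j$. Remove the generators. For each nonempty multiset $\mathbf a$ of generators, create:
\begin{itemize}
\item the terms $(g,\mathbf a)$, where $g\in\mathcal T_{3j+1}$ and $\{g\}+\mathbf a$ is connected, with value $\kappa\, E_{\mathbf a}[\ad A]W_g$; here $\kappa=|\mathbf a|/(|\mathbf a|+1)$ if $g$ is a generator and $\kappa=1$ otherwise;
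\item the polymers $(\Gamma,\mathbf a)$, where $\Gamma$ may be empty and $\Gamma+\mathbf a$ is connected, with value $E_{\mathbf a}[\ad A]\,w_\Gamma$.
\end{itemize}

\medskip
\noindent\textbf{(c) From level $3j+2$ to level $3j+3$.} Remove the polymers of momentum zero. Let $\mathbf c$ be a nonempty multiset of such polymers and let $\Gamma\subset\mathcal P_{3j+2}$. If $\Gamma+\mathbf c$ is connected and has cardinality at least two, create the polymer $(\Gamma,\mathbf c)$ with value $w_\Gamma E_{\mathbf c}[-w]$.

\subsection{Tree structure}

Unfolding the children turns a diagram $g$ into a rooted tree whose leaves are modes. Let $b(v)$ be the level at which the vertex $v$ was created. For $l\le b(g)$, we call $v$ \textit{alive} at level $l$ if $b(v)\le l$ and $v$ is the root or its parent was created after level $l$. The vertices alive at level $l$ are diagrams of that level. Their subtrees partition the leaves, so their sizes add up to $n(g)$.

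Terms, and polymers of momentum zero, will be called \textit{errors}. Put $\lambda=(3/2)^{1/3}$.

\begin{lemma}\label{l:size}
The following hold.
\begin{enumerate}
\item[(i)] If $\nu(g)\ne0$, then $|\omega\cdot\nu(g)|\ge e^{-4\tau n(g)}$.
\item[(ii)] An error of level $3j+3$ is resonant at step $j$, or it contains at least two errors alive at level $3j$.
\item[(iii)] Errors of level $l$, and diagrams created at level $l$, have size at least $\lambda^l/(9\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), walk around a spanning tree of $S(g)$. Write $(x,\nu(g)_x)$ at the first visit to $x$ and $(x,0)$ at the other visits. This word has length at most $4n(g)$, and we apply \eqref{e:NR} to the full interval.

For (ii), note that every created diagram has a child that is an error. It is therefore enough to find two such children of a diagram created during step $j$. A term created in (b) has at least two. A term kept in (b) is resonant or has momentum zero. In the latter case it was created in (a) as $(g,\Gamma)$, and every member of the nonempty set $\Gamma$ has momentum zero. A polymer of level $3j+3$ with momentum zero was created in (c). It has at least two children, all of momentum zero.

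By (i), a term resonant at step $j$ has size at least $u_j/(4\tau)=u_{j+1}/(6\tau)$. By (ii) and induction, errors of level $3j$ have size at least $u_j/(6\tau)$. Every diagram created during step $j$ contains such an error. This gives (iii).
\end{proof}

A diagram of size $n$ thus has at most $Cn\lambda^{-l}$ vertices with $b(v)=l$. Each of these satisfies $\log_2(2+n(v))\le C\lambda^{-l/2}n(v)$. Summing over $l$, we get
\begin{equation}\label{e:vertices}
\sum_v\big(1+b(v)+\log_2(2+n(v))\big)\le Cn .
\end{equation}

\subsection{Formal conjugation}

Fix a finite $\Lambda$, write $L=L_{\omega,\Lambda}$, and retain only the diagrams supported in $\Lambda$. Multiply each $V_\alpha$ by $z^{|\alpha|}$, where $z$ is a formal variable. There are finitely many diagrams of each size at each level. By Lemma \ref{l:size}(iii), only finitely many levels create diagrams of a given size. All the sums below are therefore formal power series in $z$. Let $A^{(j)}$ be the sum of the $A_a$ over the generators of step $j$, and set
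\begin{equation}\label{e:U}
U=e^{-A^{(0)}}e^{-A^{(1)}}e^{-A^{(2)}}\cdots .
\end{equation}

\begin{prop}\label{p:formal}
Every coefficient of $L+V_\Lambda-ULU^{-1}$ has momentum zero.
\end{prop}

\begin{proof}
Let $\mathcal U_l$ be the composition of the maps $e^{\ad A^{(j)}}$ with $3j+2\le l$, the latest on the left. We construct a series $R_l$ of momentum zero and a momentum preserving map $K_l$ such that
\begin{equation}\label{e:invariant}
\mathcal U_l(L+V_\Lambda-R_l)=L+\sum_{g\in\mathcal T_l}W_g,\qquad \mathcal U_lK_l=\sum_{\Gamma\subset\mathcal P_l}w_\Gamma .
\end{equation}
Start with $R_0=0$ and $K_0=\operatorname{Id}$. At a given level, write $W$ for the sum of the values of the terms.

In move (a), let $W^0$ be the part of $W$ of momentum zero, and add $K_lW^0$ to $R_l$. The right side of the first identity changes by $-\sum_\Gamma w_\Gamma W^0$. The empty set cancels $W^0$. By \eqref{e:kill}, the other sets give the new terms.

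In move (b), let $W'$ be the sum of the values of the generators. Then $[A^{(j)},L]=-W'$, and so
$$
e^{\ad A^{(j)}}(L+W)=L+W-W'+\sum_{m\ge1}\frac{(\ad A^{(j)})^m}{m!}\Big(W-\frac{W'}{m+1}\Big).
$$
Only connected families contribute to the last sum, and they give the new terms. The right side of the second identity becomes $\sum_{\Gamma,\mathbf a}E_{\mathbf a}[\ad A]w_\Gamma$. Split $\Gamma+\mathbf a$ into connected components. This is a bijection from the pairs $(\Gamma,\mathbf a)$ onto the sets of disjoint polymers of the next level, and the summand factorizes over the components.

In move (c), multiply $K_l$ on the right by $\exp(-\sum_{\nu(\gamma)=0}w_\gamma)$. The right side of the second identity becomes $\sum_{\Gamma,\mathbf c}w_\Gamma E_{\mathbf c}[-w]$, and we again split into components. The resulting sum depends only on the total value of the components with each given support. If $\nu(\gamma)=0$, the components $(\{\gamma\},\emptyset)$ and $(\emptyset,\{\gamma\})$ have the same support and opposite values, so both can be deleted. The remaining components are the polymers of the next level.

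This proves \eqref{e:invariant}. By Lemma \ref{l:size}(iii), the order in $z$ of $\sum_{\mathcal T_l}W_g$ tends to infinity. Hence $R_l$ converges formally to $L+V_\Lambda-ULU^{-1}$.
\end{proof}

\section{Convergence of the Lindstedt series}\label{s:convergence}

We first encode a term of size $n$ by a word of length $O(n)$. We then bound the resonances in a word by its length. These two estimates control both the number of terms and their values.

A \textit{$k$-cube} is a translate of $\{1,\dots,2^k\}^d$, where $k\ge0$. We give each $k$-cube the mass $2^{-kd}$ and denote by $\mu_k(X)$ the total mass of the $k$-cubes that meet $X$. The $k$-cubes containing a point $x$ have total mass one. Those containing $x$ but not $y$ have total mass at most $\min(1,2^{-k}|x-y|)$. Using a spanning tree, we see that for connected $S$
\begin{equation}\label{e:boundary}
2^{-kd}\,\#\{Q: Q\cap S\ne\emptyset,\ S\not\subset Q\}\le2^{1-k}|S|,\qquad\mu_k(S)\le1+2^{1-k}|S| .
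\end{equation}
By Lemma \ref{l:tour}, a finite list $X$ of points can be ordered cyclically so that
\begin{equation}\label{e:tour}
\sum_i\log_2(1+|y_{i+1}-y_i|)\le C\sum_{2^k\le\diam X}\mu_k(X).
\end{equation}

\subsection{The word of a term}

Given a term $g$, we attach to each vertex $v$ an \textit{anchor} in $S(v)$ and a word $\x(v)$ that begins and ends at the anchor.

For a leaf $\alpha=(S,\nu)$, choose any anchor and walk around a spanning tree of $S$, writing letters $(y,0)$. At the first visit to $y$, insert $|\nu_y|$ letters $(y,\operatorname{sgn}\nu_y)$. This word determines $\alpha$ and has length at most $4|\alpha|$.

For any other vertex $v$, let $X_v$ be the list of the anchors of its children. Order the children as in \eqref{e:tour} and concatenate their words. Take the anchor $y$ of the first child as the anchor of $v$, and append $(y,0)$.

The vertices of $g$ then correspond to a nested family of distinct intervals of $\x(g)$, with the same momenta.

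\begin{prop}\label{p:short}
If $g$ is a term with $W_g\ne0$, then $\ell(\x(g))\le Cn(g)$.
\end{prop}

The difficulty is that a large vertex may have many small polymers as children, far apart from each other, and this may happen at every level. We show that it cannot happen repeatedly in one place unless large diagrams overlap there.

\begin{proof}
Write $n=n(g)$. By \eqref{e:vertices} and \eqref{e:tour}, it suffices to prove that for each $k$
\begin{equation}\label{e:goal}
\sum_{v:\ n(v)\ge2^k}\mu_k(X_v)\le C(k+1)2^{-k}n,
\end{equation}
where $v$ runs over the vertices that are not leaves.

\smallskip
\textit{Step 1: inputs.} All vertices have nonzero value. Put $J(v)=\emptyset$ when $v$ is a term. Starting from the root, we assign to each polymer vertex $v$ a set $J(v)$ with $w_v\B_{J(v)}\ne0$.
\begin{itemize}
\item For a term $(g',\Gamma)$, put $J(\gamma)=S(g')$ for $\gamma\in\Gamma$.
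\item For a polymer $v=(\Gamma,\mathbf a)$, put $J(\gamma)=J(v)$ for $\gamma\in\Gamma$.
\item For a polymer $v=(\Gamma,\mathbf c)$, choose an ordering $c_1,\dots,c_m$ of $\mathbf c$ such that $w_\Gamma w_{c_m}\cdots w_{c_1}\B_{J(v)}\ne0$. Put $J(c_i)=J(v)\cup\bigcup_{i'<i}S(c_{i'})$, and $J(\gamma)=J(v)\cup\bigcup_iS(c_i)$ for $\gamma\in\Gamma$.
\end{itemize}
These sets have the required property by \eqref{e:kill} and because the factors of $w_\Gamma$ commute. By \eqref{e:kill} again, every polymer vertex $v$ meets $J(v)$.

\smallskip
\textit{Step 2: a potential.} Fix a cube $Q$. Call $v$ \textit{fed} if $J(v)$ meets $Q$, and \textit{active} if $\nu(v)$ does not vanish identically on $Q$. Set $\phi(v)=0$ if $v$ does not meet $Q$, and otherwise
$$
\phi(v)=3-2\cdot\mathbf 1_{\{v\text{ fed}\}}-\mathbf 1_{\{v\text{ active}\}} .
$$
Call $v$ \textit{enclosed} if it is a polymer with $\nu(v)\ne0$ and $S(v)\subset Q$. An enclosed vertex is fed and active, so its potential is zero. Let $\chi(v)=1$ if $v$ has an enclosed child, and $\chi(v)=0$ otherwise. We claim that, if $v$ is not a leaf,
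\begin{equation}\label{e:potential}
\phi(v)+\chi(v)\le\sum_{v'\text{ child of }v}\phi(v').
\end{equation}
We may assume that $v$ meets $Q$. We first dispose of two situations.

(A) Suppose that neither $v$ nor any of its children is fed. Then $\chi(v)=0$. If exactly one child meets $Q$, it has the same potential as $v$. If several do, the right side of \eqref{e:potential} is at least $4$.

(B) Suppose that $v$ is a polymer and that the only children meeting $Q$ are members of $\Gamma$. By connectedness, each of them also meets a member of $\mathbf a$ or $\mathbf c$, so none is enclosed. They are fed exactly when $v$ is fed, and $v$ is active exactly when one of them is active. Hence one of them has the same potential as $v$.

Now consider the four kinds of vertex.
\begin{itemize}
\item A term $(g',\mathbf a)$ falls under (A).
\item A term $v=(g',\Gamma)$ falls under (A) if $g'$ does not meet $Q$. Otherwise $\phi(g')=3$. Since $\nu(g')=0$, the equality $\chi(v)=1$ forces $v$ to be active. Thus $\phi(v)+\chi(v)\le3$.
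\item A polymer $v=(\Gamma,\mathbf a)$ falls under (A) if it is not fed, and under (B) if no member of $\mathbf a$ meets $Q$. Otherwise $\phi(v)+\chi(v)\le2\le\phi(a)$ for some $a\in\mathbf a$.
\item A polymer $v=(\Gamma,\mathbf c)$ falls under (B) if no $c_i$ meets $Q$. Otherwise take the first $c_i$ that meets $Q$. It is not active, and it is fed exactly when $v$ is fed. Again $\chi(v)=1$ forces $v$ to be active. Thus $\phi(v)+\chi(v)\le\phi(c_i)$.
\end{itemize}
This proves \eqref{e:potential}.

\smallskip
\textit{Step 3: summation.} Let $l$ be the least level with $\lambda^l\ge2^k$. If $n(v)\ge2^k$, then \eqref{e:boundary} gives $\mu_k(X_v)\le3\cdot2^{-k}n(v)$. The vertices with $b(v)\le l$ therefore contribute at most $3l\,2^{-k}n$ to \eqref{e:goal}.

Call $v$ \textit{late} if $b(v)>l$, and suppose that there are late vertices. Their number is at most $C2^{-k}n$. Each child of a late vertex is late or alive at level $l$. For a $k$-cube $Q$, let $m(Q)$ be the number of vertices alive at level $l$ that meet $Q$ and are not enclosed. Summing \eqref{e:potential} over the late vertices gives
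$$
\sum_{v\text{ late}}\chi(v)\le3m(Q).
$$
If $v$ is late and $Q$ meets $X_v$, there are three possibilities: $Q$ contains the anchor of a late child of $v$, or a child of $v$ is counted in $m(Q)$, or $\chi(v)=1$. Hence
$$
\sum_{v\text{ late}}\mu_k(X_v)\le C2^{-k}n+4\cdot2^{-kd}\sum_Qm(Q).
$$
Each vertex $v'$ alive at level $l$ contributes at most $C2^{-k}n(v')$ to $2^{-kd}\sum_Qm(Q)$. For a polymer of nonzero momentum this is the first bound in \eqref{e:boundary}. For an error it follows from the second bound, since $n(v')\ge2^k/(9\tau)$ by Lemma \ref{l:size}. The sizes $n(v')$ add up to $n$, and \eqref{e:goal} follows.
\end{proof}

\subsection{Families of resonances}

The next result replaces the Siegel--Bryuno lemma. For an interval $I$ of a word, $\diam I$ denotes the diameter of $\{x_i:i\in I\}$.

\begin{prop}\label{p:siegel}
Let $\x$ be a word with all $|m_i|\le1$, and let $\mathcal F$ be a nested family of intervals with nonzero momenta. For each $j\ge0$, let $\mathcal M_j\subset\mathcal F$ consist of pairwise disjoint intervals with $|\omega\cdot\nu(I)|<e^{-u_j}$. Then
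$$
\sum_ju_j\,\#\mathcal M_j\le C\Theta,\qquad\Theta:=\ell(\x)+\sum_{I\in\mathcal F}\log_2(2+\diam I).
$$
\end{prop}

\begin{proof}
We cut $\mathcal F$ into pieces in which disjoint intervals have independent momenta, and apply \eqref{e:NR} to each piece.

\smallskip
\textit{Step 1: the pieces.} For a set $I$ of indices, let $p_y(I)=\#\{i\in I:x_i=y\}$. Given $I\subset G$ in $\mathcal F$, call $I$ \textit{free in $G$} if
\begin{equation}\label{e:free}
|\nu(I)_y|>p_y(G\setminus I)\quad\text{for some site }y .
\end{equation}
In particular $G$ is free in itself. Suppose that $I_1,\dots,I_q$ are disjoint and free in $G$, and let $y_1,\dots,y_q$ be corresponding sites in \eqref{e:free}. The matrix $(\nu(I_k)_{y_i})_{i,k}$ is strictly diagonally dominant. Thus the momenta $\nu(I_k)$ are linearly independent.

We define a forest of \textit{heads}. Its roots are the maximal members of $\mathcal F$. The \textit{successors} of a head $G$ are the maximal members of $\mathcal F$ among those that lie in $G$ and are not free in $G$. They are heads in turn. Every $I\in\mathcal F$ is free in the smallest head containing it. Let $\mathcal F_G$ be the set of those $I$ for which this head is $G$. If $G'$ is a successor of $G$, then
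\begin{equation}\label{e:successor}
|\nu(G')_y|\le\min\big(p_y(G'),\,p_y(G\setminus G')\big)\quad\text{for all }y .
\end{equation}

For a head $G$, form a word $\x_G$ from the subword indexed by $G$ by replacing the block of each successor $G'$ with
\begin{equation}\label{e:block}
(x',0),\ (y_1,\nu(G')_{y_1}),\ \dots,\ (y_q,\nu(G')_{y_q}),\ (x'',0).
\end{equation}
Here $x'$ and $x''$ are the first and last sites of the block, and $y_1,\dots,y_q$ is $\supp\nu(G')$ ordered as in \eqref{e:tour}. A member of $\mathcal F_G$ contains every successor of $G$ that it meets. Hence $\mathcal F_G$ becomes a nested family in $\x_G$, with unchanged momenta.

Let $\rho_j$ be the rank of the momenta of $\mathcal F_G\cap\bigcup_{j'\ge j}\mathcal M_{j'}$. Then $\rho_j\ge\#(\mathcal F_G\cap\mathcal M_j)$, and $\rho_j=0$ for large $j$. Extending bases as $j$ decreases, we choose $\rho_j-\rho_{j+1}$ members of $\mathcal F_G\cap\mathcal M_j$ for each $j$, so that all the chosen momenta are independent. By \eqref{e:NR},
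$$
\tau\ell(\x_G)\ge\sum_j(\rho_j-\rho_{j+1})u_j\ge\frac13\sum_j\rho_ju_j .
$$
It remains to prove that $\sum_G\ell(\x_G)\le C\Theta$.

\smallskip
\textit{Step 2: counting successors.} Let $\pi$ be a positive measure of total mass $\bar\pi$ on the indices, and let $\theta>0$. We claim that
\begin{equation}\label{e:forest}
\#\{(G,G'):G'\text{ successor of }G,\ \pi(G')\ge\theta,\ \pi(G\setminus G')\ge\theta\}\le3\bar\pi/\theta .
\end{equation}
The heads of measure at least $\theta$ form a forest with at most $\bar\pi/\theta$ leaves. At most $2\bar\pi/\theta$ of its vertices have a sibling in this forest with the same parent. As $G'$ runs over the vertices that are the only child of their parent $G$ in this forest, the sets $G\setminus G'$ are pairwise disjoint. At most $\bar\pi/\theta$ of these sets have measure at least $\theta$. This proves \eqref{e:forest}.

\smallskip
\textit{Step 3: the total length.} Outside the blocks \eqref{e:block}, each letter of $\x$ and each jump between consecutive letters occurs in at most one word $\x_G$. These contribute at most $\ell(\x)$ in total. The block of $G'$ has length at most
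\begin{equation}\label{e:blocklength}
C\log_2(2+\diam G')+2\sum_y\#\{i\ge0:2^i\le|\nu(G')_y|\}+C\sum_{2^k\le\diam G'}\mu_k(\supp\nu(G')).
\end{equation}
We sum over all successors $G'$. The first term gives at most $C\Theta$. For the second, use \eqref{e:successor} and apply \eqref{e:forest} with $\pi=p_y$ and $\theta=2^i$. The result is at most $12p$, where $p$ is the number of letters of $\x$.

For the third term, let $p_Q(I)$ count the indices $i\in I$ with $i\ge2$, $x_i\in Q$ and $x_{i-1}\notin Q$. If $Q$ meets $\supp\nu(G')$, then both $G'$ and $G\setminus G'$ have a letter in $Q$, by \eqref{e:successor}. These two sets consist of at most three intervals. Unless $Q$ contains the first site of one of these intervals, we have $p_Q(G')\ge1$ and $p_Q(G\setminus G')\ge1$. The exceptional $k$-cubes have mass at most $3$. Applying \eqref{e:forest} with $\pi=p_Q$ and $\theta=1$, we obtain
$$
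\sum_{G'}\big(\mu_k(\supp\nu(G'))-3\big)_+\le3\sum_{i=2}^p\min\big(1,2^{-k}|x_i-x_{i-1}|\big).
$$
The sum of the right side over $k$ is at most $C\ell(\x)$. The constants $3$ are absorbed in the first term of \eqref{e:blocklength}. This completes the proof.
\end{proof}

\subsection{Bounds on the series}

\begin{teor}\label{t:bound}
Every term satisfies $\|W_g\|\le e^{(C-s-s_0)n(g)}$. Counting all levels together, there are at most $e^{Cn}$ terms of size $n$ with nonzero value whose support contains a given site.
\end{teor}

\begin{proof}
Let $W_g\ne0$ and $n=n(g)$. In the tree of $g$, let $\mathsf e_j$ be the number of errors alive at level $3j$. Let $\mathsf r_j$ be the number of vertices alive at level $3j+1$ that are resonant at step $j$. The latter vertices correspond to disjoint intervals of $\x(g)$. The interval of a vertex $v$ has diameter at most $n(v)$. Propositions \ref{p:short} and \ref{p:siegel}, together with \eqref{e:vertices}, therefore give
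$$
\sum_ju_j\mathsf r_j\le Cn .
$$
By Lemma \ref{l:size}(ii), $\mathsf e_{j+1}\le\mathsf r_j+\frac12\mathsf e_j$. Hence $u_{j+1}\mathsf e_{j+1}\le\frac32u_j\mathsf r_j+\frac34u_j\mathsf e_j$. Since $\mathsf e_0\le n$, summation yields
$$
\sum_ju_j\mathsf e_j\le4n+6\sum_ju_j\mathsf r_j\le Cn .
$$
A generator $a$ of step $j$ satisfies $\|\ad A_a\|\le2e^{u_j}\|W_a\|$. At most $\mathsf e_j$ of them occur in the tree, since each contains an error alive at level $3j$. By \eqref{e:E} and induction on the tree,
$$
\|W_g\|\le\prod_j(2e^{u_j})^{\mathsf e_j}\prod_{\text{leaves }\alpha}\|V_\alpha\|\le e^{(C-s-s_0)n}.
$$

To count the terms, write a dot for each letter of $\x(g)$ and put brackets around the interval of each vertex $v$. After the opening bracket, write $b(v)$ in unary notation, and a symbol indicating to which entry of its parent's pair $v$ belongs. This string and $\x(g)$ determine $g$. The string uses a fixed finite alphabet, and it has length at most $Cn$ by \eqref{e:vertices} and Proposition \ref{p:short}. The word has length at most $Cn$ and visits the given site. By Lemma \ref{l:words}, there are at most $e^{Cn}$ possibilities.
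\end{proof}

\section{Renormalization and limits of eigenstates}

\subsection{Proof of Theorem \ref{t:main}.}

Apply the construction to $tV$ with $|t|\le1$. This multiplies the value of each diagram by $t^m$, where $m\ge1$ is its number of leaves. A term is a generator at no more than one step. For each generator put
$$
\zeta(a)=e^{sn(a)}\max\big(2\|A_a\|,\|W_a\|\big).
$$
By Theorem \ref{t:bound} and Lemma \ref{l:size}(i), we can choose $s_0=s_0(d,\tau)\ge1$ so that
\begin{equation}\label{e:zeta}
\sum_{a:\ x\in S(a)}\zeta(a)e^{|S(a)|}\le\frac{|t|}{10}\qquad\text{for all }x .
\end{equation}

Fix $\Lambda$ and write $L=L_{\omega,\Lambda}$. The bounded operators $B$ that preserve the domain of $L$ and have $[B,L]$ bounded form a Banach algebra with norm $\|B\|+\|[B,L]\|$. We have $[A_a,L]=-W_a$ when $S(a)\subset\Lambda$. By \eqref{e:zeta}, the product \eqref{e:U} and its inverse converge in this algebra, as absolutely convergent power series for $|z|,|t|\le1$. Let $U_\Lambda(t)$ be the value at $z=1$.

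Expanding the exponentials by \eqref{e:E}, we get
$$
U_\Lambda^{\mp1}OU_\Lambda^{\pm1}=\sum_{\mathbf a}F^\pm_{\mathbf a}O .
$$
The sum is over multisets of generators, from all steps, supported in $\Lambda$. The map $F_{\mathbf a}^\pm$ is independent of $\Lambda$. It is a combination of ordered products of the $\ad A_a$, $a\in\mathbf a$, with coefficients whose moduli add up to at most one.

If $O\in\B_X$, then $F^\pm_{\mathbf a}O=0$ unless every connected component of $\mathbf a$ meets $X$. Let $O_Y^\pm$ be the sum over the nonempty $\mathbf a$ with $X\cup\bigcup_{a\in\mathbf a}S(a)=Y$. Lemma \ref{l:cluster} and \eqref{e:zeta} give
$$
\sum_Ye^{s|Y\setminus X|}\|O_Y^\pm\|\le\big(e^{|t||X|/5}-1\big)\|O\|,
$$
which proves (ii).

The same expansion holds with $L$ in place of $O$. For nonempty $\mathbf a$, the operator $F^-_{\mathbf a}L$ is independent of $\Lambda$, because the innermost commutator is some $-W_a$. It vanishes unless $\mathbf a$ is connected. Define
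$$
R(t)_{S,0}=tV_{S,0}-\sum F_{\mathbf a}^-L,
$$
where the sum is over the connected $\mathbf a$ of total momentum zero whose supports have union $S$. Lemma \ref{l:cluster}, with $X$ a point of $S$, gives
$$
e^{s|S|}\|R(t)_{S,0}\|\le|t|e^{-s_0}+e^{|t|/5}-1\le|t| .
$$
By construction, $R(t)_\Lambda$ is the part of momentum zero of $L+tV_\Lambda-U_\Lambda LU_\Lambda^{-1}$. By Proposition \ref{p:formal}, it is the whole of this operator. This proves (i).

Let $t$ be real, and let $\bar g$ be obtained from $g$ by reversing the momentum of every leaf. The three moves respect this involution. By induction on the level,
$$
W_{\bar g}=W_g^*,\qquad A_{\bar a}=-A_a^*,\qquad w_{\bar\gamma}(O^*)=(w_\gamma O)^* .
$$
Thus each $A^{(j)}$ is skew-adjoint, and $F^-_{\bar{\mathbf a}}L=(F^-_{\mathbf a}L)^*$. This proves (iii). \qed

\subsection{Proof of Theorem \ref{t:loc} and Corollary \ref{c:any}.}

\begin{proof}[Proof of Theorem \ref{t:loc}]
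Conjugate the commutator in (i) by $U_\Lambda$, and expand both observables by Theorem \ref{t:main}(ii). Since the $N_x$ commute, conjugation by $e^{iTL_{\omega,\Lambda}}$ enlarges a support by at most $2r$. A pair of sets $Y,Y'$ can therefore contribute only if
$$
|Y\setminus X|+|Y'\setminus X'|\ge\dist(X,X')-2r .
$$
Summing over these pairs proves (i).

For free spins, the eigenvalues $\omega\cdot\eta$, $\eta\in\{0,1\}^\Lambda$, are distinct by \eqref{e:NR}. The eigenstates of $H_\Lambda$ are thus $O\mapsto\varphi_\eta(U_\Lambda^*OU_\Lambda)$. By Theorem \ref{t:main}(ii), the conjugations by $U_\Lambda$ and by $U_\Lambda^*$ converge in norm on every local observable. They are isometric and mutually inverse, so their limits extend to mutually inverse automorphisms. The map $\eta\mapsto\varphi_\eta$ is weak-$\star$ continuous on the compact space $\{0,1\}^{\Z^d}$. Hence every limit of eigenstates has the form $\varphi_\eta\circ\Phi_t$. Restricting a fixed $\eta$ to $\Lambda$ shows that each of these states occurs.
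\end{proof}

\begin{proof}[Proof of Corollary \ref{c:any}]
Let $\delta=\|V\|_{s+s_0}$. By Theorem \ref{t:freq}, choose a $\tau$-nonresonant $\omega$ within $1/2$ of $h/\delta$. Apply Theorem \ref{t:main} to $V/\delta$ at $t=1$, and put $D=\sum_x(\delta\omega_x-h_x)N_x-\delta R(1)$. Then $\|D\|_s\le(e^s/2+1)\delta$, and $U_\Lambda(1)$ conjugates $L_{h,\Lambda}+V_\Lambda+D_\Lambda$ to $\delta L_{\omega,\Lambda}$.
\end{proof}

\section{Comparison with earlier proofs}

The tree method of \cite{El89,El96,GM,Ar23} combines cancellations among repeated divisors with a Siegel--Bryuno count of the remaining ones. Here the count based on single divisors, Lemma \ref{l:size}(i), gives only $u_j\mathsf r_j\le Cn$ for each $j$. There are about $\log n$ relevant values of $j$, so the resulting bound is $e^{Cn\log n}$. Proposition \ref{p:siegel} removes the logarithm by treating all scales at once. We need no explicit cancellation of small divisors, because a resonant term is simply postponed to a later step.

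The idea of bounding products of divisors probabilistically when they are independent, and of exploiting spatial overlap when they are not, is due to Imbrie \cite{Im}. It was developed in \cite{DGHP}, where diagrams are also grouped in order to avoid factorials. In those works the divisors contain all the energy corrections and depend on the surrounding spins. The counterterm keeps our divisors linear in $\omega$. This allows a single arithmetic condition for all perturbations and a purely combinatorial treatment of dependence.

The price is that the counterterm must be found. Move (c) updates an approximate inverse together with the solution, as in the Newton--Moser method \cite{Ha}. It ensures that every polymer that persists through many steps has nonzero momentum. This is the property used in Proposition \ref{p:short}.

\appendix

\section{Counting lemmas}

\begin{lemma}\label{l:tour}
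Every finite list $X$ of points of $\Z^d$ has a cyclic ordering that satisfies \eqref{e:tour}, with $C=C(d)$.
\end{lemma}

\begin{proof}
We may assume that $\diam X\ge1$. Let $K$ be the largest integer with $2^K\le\diam X$. Then $X$ lies in a $(K+1)$-cube. Subdivide this cube dyadically, and order $X$ so that the points of each dyadic subcube are consecutive.

Suppose two consecutive points are separated by the subdivision into $k$-cubes for exactly $m$ values of $k$. Their contribution to \eqref{e:tour} is at most $Cm$. The total is therefore at most $C\sum_{k\le K}M_k$, where $M_k$ is the number of dyadic $k$-cubes meeting $X$. Choose one point of $X$ in each of these cubes. An arbitrary $k$-cube contains at most $2^d$ of the chosen points, so $M_k\le2^d\mu_k(X)$.
\end{proof}

\begin{lemma}\label{l:words}
There is $\beta=\beta(d)$ such that at most $m2^{\beta m}$ words of length at most $m$ visit a given site.
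\end{lemma}

\begin{proof}
For large $\beta$,
$$
\sum_{m'\in\Z}(2+|m'|)^{-\beta}\sum_{y\in\Z^d}(1+|y|)^{-\beta}\le\frac12 .
$$
The sum of $2^{-\beta\ell(\x)}$ over the words with a given first site is then at most one. So there are at most $2^{\beta m}$ words of length at most $m$ up to translation. Each has at most $m$ translates that visit the given site.
\end{proof}

\begin{lemma}\label{l:cluster}
Consider countably many objects $a$ with finite nonempty supports $S(a)$ and weights $\zeta(a)\ge0$. Assume that $\sum_{a:\,x\in S(a)}\zeta(a)e^{|S(a)|}\le\delta\le1/2$ for all $x$. Then
$$
\sum_{\mathbf a}\prod_{a\in\mathbf a}\zeta(a)\le e^{2\delta|X|},
$$
where the sum is over the finite multisets, including the empty one, all of whose connected components meet $X$.
\end{lemma}

\begin{proof}
This is a standard cluster estimate. Let $Z_k(X)$ be the sum restricted to multisets with at most $k$ distinct members, so that $Z_0=1$. Remove from $\mathbf a$ the members that meet $X$. Each component of the remainder meets a removed member, and we assign it to one of these. By induction on $k$,
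$$
Z_{k+1}(X)\le\prod_{a\text{ meets }X}\Big(1+\frac{\zeta(a)}{1-\zeta(a)}Z_k(S(a))\Big)\le\exp\Big(2\sum_{a\text{ meets }X}\zeta(a)e^{|S(a)|}\Big)\le e^{2\delta|X|}.\qedhere
$$
\end{proof}

\section{Nonresonant frequencies}

We use the Lov\'asz local lemma in the following form \cite[Lemma 5.1.1]{AS}. Let finitely many events $\mathcal E_i$ be determined by independent random variables, and write $i\sim i'$ if $i\ne i'$ and the two events share a variable. If there are $z_i\in[0,1)$ with $\mathbb P(\mathcal E_i)\le z_i\prod_{i'\sim i}(1-z_{i'})$ for all $i$, then with positive probability none of the events occurs. For an earlier use of this lemma in Diophantine approximation, see \cite{PS}.

\begin{proof}[Proof of Theorem \ref{t:freq}]
Take the $\omega_x$ independent and uniform in $[h_x-\frac12,h_x+\frac12]$. Let $\nu_1,\dots,\nu_q$ be linearly independent, finitely supported integer vectors. The joint density of the variables $\omega\cdot\nu_i$ is at most one. To see this, choose $q$ coordinates that give a nonzero minor, which is an integer, and condition on the others. The same holds for every subfamily.

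We have $|y|^{-1/2}\le1+f(y)$, where $f(y)=|y|^{-1/2}\mathbf 1_{|y|\le1}$ has integral $4$. Expanding the product gives
$$
\mathbb E\prod_{i=1}^q|\omega\cdot\nu_i|^{-1/2}\le5^q .
$$

For a word $\x$ with $p$ letters, let $\mathcal E_\x$ be the event that \eqref{e:NR} fails for some nested family with independent momenta. Such a family has $q\le p$ members. It is described by a string of dots and brackets of length at most $3p$, so there are at most $4^{3p}$ of them. By Markov's inequality,
$$
\mathbb P(\mathcal E_\x)\le320^pe^{-\tau\ell(\x)/2}.
$$
Put $z_\x=e^p\,\mathbb P(\mathcal E_\x)$. By Lemma \ref{l:words}, we can choose $\tau=\tau(d)$ so that the sum of $z_\x$ over the words visiting any given site is at most $1/2$. The event $\mathcal E_\x$ depends on at most $p$ sites. Since $1-z\ge e^{-2z}$ on $[0,\frac12]$, we get
$$
z_\x\prod_{\x'\sim\x}(1-z_{\x'})\ge z_\x e^{-p}=\mathbb P(\mathcal E_\x).
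$$
By the local lemma, any finite collection of these events can be avoided. They are open subsets of a compact product of intervals, so all of them can be avoided at once.

Taking $h_x=3/2$, we see that the $\tau$-nonresonant elements of $[1,2]^{\Z^d}$ form a nonempty, compact, translation invariant set. Such a set carries an invariant ergodic probability measure.
\end{proof}

\end{document}
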